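# The Zilber–Pink conjecture for tori and semiabelian varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Zilber–Pink conjecture for subvarieties of any dimension of any semiabelian variety over $\overline{\mathbb Q}$. This includes Zilber's conjecture on intersections with tori. We also prove a version in which the subgroups are enlarged by a group of finite rank and by points of small height.

## 1. Introduction

Let $G$ be a semiabelian variety over $\overline{\mathbb Q}$. Let $G^{[r]}$ be the union of its algebraic subgroups of codimension at least $r$. Fix a canonical height $\hat h$ as in [Kü], and put $G_\varepsilon=\{z\in G(\overline{\mathbb Q}):\hat h(z)\le\varepsilon\}$. Subvarieties are closed and irreducible. A subvariety is *transverse* if it lies in no translate of a proper algebraic subgroup.

**Theorem A.** *Let $V\subset G$ be a subvariety of dimension $d$ contained in no proper algebraic subgroup. Then $V\cap G^{[d+1]}$ is not Zariski dense in $V$.*

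**Theorem B.** *Let $V\subset G$ be transverse of dimension $d$, and let $\Gamma\subset G(\overline{\mathbb Q})$ be a subgroup of finite rank. Then for some $\varepsilon>0$ the set $V\cap(G^{[d+1]}+\Gamma+G_\varepsilon)$ is not Zariski dense in $V$.*

The *defect* of a subvariety is its codimension in the smallest torsion coset containing it. A subvariety of $V$ is *optimal* if every strictly larger subvariety of $V$ has larger defect. Barroero and Dill proved that Theorem A, for all $G$ and $V$, implies the finiteness of optimal subvarieties. They also proved that this finiteness persists under extension of the ground field [BD, Theorems 12.4 and 10.7]. Hence we obtain:

**Corollary C.** *Every subvariety of $G_{\mathbb C}$ has only finitely many optimal subvarieties, and so only finitely many maximal atypical subvarieties. In particular, Zilber's conjecture on intersections with tori holds for every subvariety of $(\mathbb C^\times)^n$.*

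The results are ineffective. We do not treat ambient groups that cannot be defined over $\overline{\mathbb Q}$.

### Previous results

The conjecture is due to Zilber [Zi], Pink [Pi] and Bombieri–Masser–Zannier [BMZ2].

- **Tori.** It was known for curves [BMZ1, Ma], in codimension at most two [BMZ2], for planes [BMZ3], and for varieties not covered by anomalous subvarieties [Ha].
- **Abelian varieties.** Habegger and Pila [HP] treated curves and non-degenerate varieties. A preprint of OpenAI from September 2026 [OAI] treats all subvarieties, and gives Theorem B for abelian varieties without the term $G_\varepsilon$.
- **Semiabelian varieties.** Barroero, Kühne and Schmidt [BKS] treated curves. Theorem B with $G^{[d+1]}$ replaced by the torsion subgroup is due to Rémond [Ré]. Its case $\Gamma=0$ is the Bogomolov conjecture, proved by David–Philippon and again by Kühne [Kü].

In October 2026, [BDK] recorded the conjecture as open even for tori when $\dim V\ge2$. As far as we know, Theorem B is new for abelian varieties too.

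### Method

We pass from a counterexample to a weighted product of varieties defined over fields of bounded degree. We construct a small section on this product and apply Faltings' product theorem. This outline descends from the method of Vojta and Faltings [Fa]. It is the one used for abelian varieties in [OAI], including the device of repeating the earlier quotients in the later factors. For products of two curves it also appears in [BDK]. We use no result from these two preprints.

Toric parts cause three difficulties. Their canonical measures are singular, their degrees are not polynomial in the characters, and non-split extensions have points of negative height on the boundary. The main new ingredient is a local lower bound for arithmetic self-intersection numbers (§6.1), which is uniform in all the moving factors. Degrees are controlled by residues (Lemma 5). The weights are chosen by a minimization (Lemma 3). Negative heights are handled by Kühne's observation [Kü] that they decay quadratically when the toric line bundle is scaled down.

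## 2. Tools

Fix $\overline{\mathbb Q}\subset\mathbb C$. Number fields are taken totally complex, and "the complex place" is the place given by this embedding. Sums $\sum_v$ over places carry the usual weights, so that heights and arithmetic intersection numbers are absolute. We put $dd^c=\frac i\pi\partial\bar\partial$.

### 2.1. Characters

Write $0\to T\to G\xrightarrow{\pi}A\to0$ and $X(G)=\operatorname{Hom}(T,\mathbb G_m)\otimes\mathbb R$. A character $\chi$ of $T$ pushes $G$ out to the complement of the zero section in a rigidified bundle $\mathcal P_\chi\in\operatorname{Pic}^0(A)$. Let $\hat h_\chi$ be the Néron–Tate height of $\mathcal P_\chi$. Let $\ell_{\chi,v}(g)$ be the logarithm of the canonical $v$-adic norm of the image of $g$.

The function $\ell_{\chi,v}:G(\mathbb C_v)\to\mathbb R$ is a continuous homomorphism, additive in $\chi$ and functorial in $G$. We extend these notations linearly to $\chi\in X(G)$. For a basis of characters and an ample symmetric bundle $N$ on $A$,
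$$\hat h(x)=\hat h_N(\pi x)+\sum_{\chi\text{ in the basis}}\ \sum_v|\ell_{\chi,v}(x)|.$$

At the complex place we write $\ell_\chi$. It is pluriharmonic, and we identify $\chi$ with the invariant holomorphic form $2\partial\ell_\chi$. The space of invariant complex $1$-forms then splits functorially into a *toric* and an *abelian* part:
$$\Omega(G)=X(G)_{\mathbb C}\oplus\Omega(A).$$

### 2.2. Arithmetic positivity

We use adelically metrized $\mathbb Q$-line bundles, written additively. Such a bundle is *nef* if its metric is semipositive and all algebraic points have non-negative height. A real number $c$ also denotes the trivial bundle with Green function $c$ at the archimedean places. Bundles on abelian varieties carry their canonical metrics. We write $\bar P\preceq\bar Q$ if $\bar Q-\bar P$ is the sum of a nef bundle and an effective divisor with non-negative Green functions.

On a projective variety of dimension $n$ over a number field $K$, we use the following standard facts ([Zh], [Yu]; see also [YZ, Chapters 4–5] and [Kü, §1]).

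**(I1)** Intersection numbers of nef bundles are non-negative and monotone for $\preceq$. Let the $\bar P_i$ be nef, and let $\bar M$ be integrable and effective with Green function $g$ at the complex place. Then
$$\bar M\cdot\bar P_1\cdots\bar P_n\ge[K:\mathbb Q]^{-1}\int g\,c_1(\bar P_1)\cdots c_1(\bar P_n).$$

**(I2)** If $\bar P$ is nef and $P^n>0$, its essential minimum is at most $\bar P^{n+1}/P^n$.

**(I3)** Let $\bar P,\bar Q$ be nef, and put $b=\bar P^{n+1}-(n+1)\bar P^n\cdot\bar Q$. If $b>0$, some positive multiple of $\bar P-\bar Q$ has a *small section*: a non-zero section over $K$ of norm at most $1$ at every place. If $P-Q$ is nef and big, the essential minimum of $\bar P-\bar Q$ is at least $b/((n+1)(P-Q)^n)$.

For rational $\chi_1,\dots,\chi_m\in X(G)$, let $\bar M(\chi_1,\dots,\chi_m)$ be the effective boundary divisor with Green functions $\max_i|\ell_{\chi_i,v}|$. For integral $\chi_i$, it is the pullback, to a suitable compactification of $G$, of the hyperplane at infinity in the projective completion of $\bigoplus_i(\mathcal P_{\chi_i}\oplus\mathcal P_{-\chi_i})$. The general case is obtained by scaling.

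**Lemma 1** (cf. [CL]). *Let $N$ be ample and symmetric on $A$, and let $c\ge0$. If $|\hat h_{\chi_i}|\le\hat h_N+c$ for all $i$, then $\bar M(\chi_1,\dots,\chi_m)+\bar N+c$ is nef.*

*Proof.* After scaling, the $\chi_i$ are integral. The bundles $\bar N+c$ and $\bar N+c\pm\bar{\mathcal P}_{\chi_i}$ are nef: canonical metrics on ample bundles are semipositive, and the heights are non-negative. The bundle in question is the tautological quotient of their direct sum, with the maximum metric, so it is nef. ∎

### 2.3. The product theorem

Let $\Pi$ be a polynomial in $m$ blocks of variables. Its *index* at $\xi=(\xi_1,\dots,\xi_m)$ with respect to $(D_1,\dots,D_m)$ is the least value of $\sum_j|\mathbf i_j|/D_j$ over the multi-indices $\mathbf i$ of its non-zero Taylor coefficients at $\xi$.

**(PT)** *Given the numbers of variables and $c>0$, there is $C$ with the following property. Let $\Pi\ne0$ have coefficients in a number field $K$ and degree at most $D_j$ in block $j$, where $D_j/D_{j+1}\ge C$. Suppose it has index at least $c$ at an algebraic point $\xi$. Then some $\xi_j$ is a zero of a non-zero polynomial of degree at most $C$, defined over an extension of $K$ of degree at most $C$, and of height at most $C(h(\Pi)+\sum_iD_i)/D_j$.*

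This is Evertse's form [Ev] of Faltings' product theorem. It places each component of the index locus in a proper product variety with these bounds, and the Chow form of a proper factor gives the polynomial. For $m=1$, add an unused block.

## 3. Reductions

**Theorem 2.** *Theorem B holds for $\Gamma=0$.*

*Theorem 2 implies Theorem B.* Let $g_1,\dots,g_\rho\in\Gamma$ span $\Gamma\otimes\mathbb Q$, and put $m=\rho\dim G+1$. Take points $x_i=h_i+\gamma_i+z_i\in V$ for $1\le i\le m$, with $h_i\in H_i$, $\operatorname{codim}H_i\ge d+1$, $\gamma_i\in\Gamma$ and $z_i\in G_\varepsilon$. Write $n_i\gamma_i=\sum_lc_{il}g_l$ with integers $c_{il}$ and $n_i\ge1$. The group
$$\{(g',y)\in G^\rho\times G^m:\ n_iy_i-\textstyle\sum_lc_{il}g'_l\in H_i\text{ for all }i\}$$
has dimension $\rho\dim G+\sum\dim H_i$. Its image in $G^m$ has codimension at least $md+1$ and contains $(x_i-z_i)_i$. Now apply Theorem 2 to the transverse variety $V^m$. ∎

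*Theorem 2 implies Theorem A.* Fix $g\in V$. Then $V-g$ is transverse in the subgroup $G'$ that it generates. If a subgroup $H$ meets $V$, then $V\subset H+G'$, so $H+G'=G$. Thus $\operatorname{codim}_{G'}(H\cap G')=\operatorname{codim}_GH$.

Put $m=\dim G+1$, and take $x_i\in V\cap H_i$ with $\operatorname{codim}H_i\ge d+1$. The image in $G'^m$ of
$$\{(g',y)\in G\times G'^m:\ g'+y_i\in H_i\text{ for all }i\}$$
has codimension at least $md+1$ and contains $(x_i-g)_i$. Apply Theorem 2 to $(V-g)^m$. ∎

The rest of the paper proves Theorem 2. Take a counterexample with $d$ minimal among all $G$ and $V$. Clearly $d\ge1$. There is a generic sequence in $V$ of the form
$$x_k=h_k+z_k,\qquad h_k\in H_k,\quad\operatorname{codim}H_k=r\ge d+1,\quad\hat h(z_k)\to0.$$

Fix a non-principal ultrafilter on the indices $k$. **All limits and estimates are taken along it, and assertions about $k$ hold for almost all $k$.** Implied constants do not depend on $k$, and we often omit the index $k$.

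Put $W_k=\Omega(G/H_k)$ and $\kappa=1+1/d$. Let $G'$ be a fixed quotient of $G$, in which the image of $V$ has dimension $d'$. If $d'<d$, minimality gives $\dim(W_k\cap\Omega(G'))\le d'$, because this number is the codimension of the image of $H_k$. Since $d+1-d'\ge\kappa(d-d')$, we have in all cases
$$r-\dim(W_k\cap\Omega(G'))\ge\kappa(d-d').\tag{1}$$

## 4. The choice of weights

A *chain* is a sequence $G=G_s\to\dots\to G_1\to G_0=0$ of quotients by connected subgroups, with strictly decreasing dimensions. Let $V_j$ be the closure of the image of $V$ in $G_j$. Put $\tilde G=\prod_{j=1}^sG_j$, with abelian quotient $\tilde A=\prod A_j$, and let $\Delta:G\to\tilde G$ be the diagonal map.

Given weights $\lambda_j>0$, let $S$ be the automorphism of $\Omega(\tilde G)=\bigoplus_j\Omega(G_j)$ that multiplies the toric part of the $j$-th summand by $\lambda_j$ and its abelian part by $\lambda_j^{1/2}$. Put
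$$U_k=S^{-1}\Omega(\tilde G/\Delta H_k),\qquad U=\lim U_k,$$
the limit being taken in a Grassmannian. Both spaces are the sums of their toric and abelian parts; we write $U=U_T\oplus U_A$. The toric part of $U$ is defined over $\mathbb R$.

**Lemma 3.** *There are a fixed chain and rational weights $\lambda_j=\lambda_{j,k}$, with $\lambda_1=1$ and $\lambda_{j+1}/\lambda_j\to0$, such that the following hold.*

*(a) For each $j$, the space $U$ contains the subspace $\Omega(G_{j-1})$ of the $j$-th summand.*

*(b) Let $B_j\subset\ker(G_j\to G_{j-1})$ be connected subgroups, and $B=\prod B_j$. Let $f_j$ be the generic fibre dimension of $V_j\to G_j/B_j$. Then the space $U|_B$ of restrictions to $B$ has dimension at least $\kappa\sum_jf_j$.*

*Proof.* **Step 1: a function to minimize.** Given a chain, choose an *adapted basis* of $\Omega(G)$. This means that each basis vector is toric or abelian and has a level, and that the vectors of level at most $j$ span $\Omega(G_j)$. Let $j(i)$ be the level of the $i$-th vector.

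Fix generators $w^T_k,w^A_k$ of the top exterior powers of the two parts of $W_k$. For a set $I=I_T\sqcup I_A$ of basis indices of the corresponding sizes, put $p_I=|w^T_{I_T}|\,|w^A_{I_A}|^2$, using Plücker coordinates. For $0\le t_1\le\dots\le t_s$ define
$$\Phi_k(t)=\max_I\Big(\log p_I+\sum_{i\in I}t_{j(i)}\Big)-\kappa\sum_j(\dim V_j-\dim V_{j-1})\,t_j.$$

Put $\lambda_j=e^{-t_j}$. Let $S_0$ multiply the toric and abelian basis vectors of level $j$ by $\lambda_j$ and $\lambda_j^{1/2}$ respectively. The maximum above equals
$$\log\|S_0^{-1}w^T\|+2\log\|S_0^{-1}w^A\|+O(1).$$
A change of adapted basis is block triangular, so it changes $\Phi_k$ by $O(1)$, uniformly in $t$.

**Step 2: minimization.** By row reduction, some $I$ with $p_I\ne0$ has exactly $\dim(W_k\cap\Omega(G_j))$ elements of level at most $j$, for every $j$. In the corresponding affine function of $t$, each increment $t_{j+1}-t_j$ (with $t_0=0$) has a non-negative coefficient, by (1). So the convex piecewise linear function $\Phi_k$ is bounded below and attains its minimum. Since $r\ge\kappa d$, it does so at a point with $t_1=0$.

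Up to $O(1)$, only finitely many sequences of functions $(\Phi_k)$ arise as the chain and the basis vary. Indeed, the Plücker coordinates are fixed linear forms in $w_k^T$ or $w_k^A$. Forms whose values have different non-zero orders of magnitude are linearly independent, so only finitely many orders of magnitude occur.

We can therefore choose a chain, a basis and $t=t(k)$ with $t_1=0$ that have the following property. For every other fixed chain and basis, with function $\Phi'_k$,
$$\Phi_k(t)\le\min\Phi'_k+O(1).\tag{2}$$
Merge consecutive levels for which $t_{j+1}-t_j$ is bounded, and alter $t$ by $O(1)$ to make the $\lambda_j$ rational. Then (2) persists, and $\lambda_{j+1}/\lambda_j\to0$.

**Step 3: the limit.** Put $W_\infty=\lim S_0^{-1}W_k$. The maps $S_0^{-1}\Delta^*S$ converge to the surjection $q$ that sends $(u_j)_j$ to the sum over $j$ of the level-$j$ component of $u_j$. Since $U_k=(\Delta^*S)^{-1}W_k$, we get $U=q^{-1}W_\infty$. This proves (a).

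**Step 4: variation.** Refine the chain by inserting the groups $G_j/B_j$, and use a basis adapted to the refinement. Let $J$ index the basis vectors that lie in $\Omega(G_j)$ but not in $\Omega(G_j/B_j)$, for some $j$.

The terms within $O(1)$ of the maximum in $\Phi_k(t)$ are those for which the $I$-th Plücker coordinate of $W_\infty$ is non-zero. The largest value of $|I\cap J|$ among them is the rank of the projection of $W_\infty$ to the coordinates in $J$. By Step 3, this rank is $\dim U|_B$.

Add a fixed $\tau>0$ to $t$ on the levels belonging to $J$. This is admissible for the refined chain. By (2),
$$\tau\Big(\dim U|_B-\kappa\sum_jf_j\Big)\ge-C,$$
with $C$ independent of $\tau$. Letting $\tau\to\infty$ proves (b). ∎

We fix this chain and these weights. From now on $x=(x_1,\dots,x_s)$ denotes the point $\Delta(x_k)\in\tilde G$.

## 5. An auxiliary product

### 5.1. Construction

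Let $\mathbf C$ be the ultrapower of $\mathbb C$. Let $\mathcal K_j\subset\mathbf C$ consist of the classes of sequences $(a_k)$ of algebraic numbers with
$$[\mathbb Q(a_k):\mathbb Q]\ll1,\qquad h(a_k)\ll1/\lambda_j.$$
It is an algebraically closed field containing $\overline{\mathbb Q}$. By Northcott's theorem, $\mathcal K_1=\overline{\mathbb Q}$.

As $k$ varies, the points $x_j$ define a point $\mathbf x_j\in V_j(\mathbf C)$ that is generic over $\overline{\mathbb Q}$. Let $\mathbf Z_j$ be the smallest subvariety of $G_j$ over $\mathcal K_j$ containing $\mathbf x_j$. Put
$$e_j=\dim\mathbf Z_j,\qquad e=\sum_je_j,\qquad\Lambda=\prod_j\lambda_j^{e_j}.$$
Note that $\mathbf Z_1=V_1$, which is transverse and has positive dimension.

Let $\bar G_j$ be the standard compactification of $G_j$, a bundle of products of projective lines over $A_j$. Choose a resolution of the closure of $\mathbf Z_j$ in which the preimage of $\bar G_j\setminus G_j$ is a simple normal crossings divisor. Spread these data out over a finitely generated $\overline{\mathbb Q}$-subalgebra of $\mathcal K_j$, so that all closed strata are smooth with geometrically connected fibres.

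Specializing at $k$ gives varieties $Z_j\ni x_j$. We put
$$Z=\prod_jZ_j=V_1\times Z'.$$
By construction:

- The $Z_j$ are defined over a field $K$ with $[K:\mathbb Q]\ll1$. We take $K$ to contain a field of definition of all fixed data, including $\operatorname{End}\tilde A$.
- The $Z_j$ have bounded degree, and their Chow forms have height $\ll1/\lambda_j$.
- The homology classes in $\bar G_j(\mathbb C)$ of the strata, and the multiplicities of the boundary divisors, do not depend on $k$.

### 5.2. Non-degeneracy

The *rank* of a space of forms on a variety is the dimension of its image in the cotangent space at a general point.

**Lemma 4.** *For every $v\in\operatorname{Lie}G_1(\mathbb C)$, the space $U(v)=\{u\in U:u(v,0,\dots,0)=0\}$ has rank $e$ on $Z$.*

*Proof.* It suffices to prove this for $\mathbf Z=\prod\mathbf Z_j$ over $\mathbf C$. We follow Ax's argument [Ax].

Let $F=\mathbf C(\mathbf Z)$, and let $(y_j)_j\in\mathbf Z(F)$ be the generic point. Let $\mathcal D$ be the space of $\mathbf C$-derivations of $F$ annihilated by $U(v)$. Its field of constants $F_0$ is algebraically closed in $F$. Let $Y_j$ be the locus of $y_j$ over $F_0$, and let $B_j$ be the group generated by $Y_j-Y_j$. It is connected, and it is defined over $\overline{\mathbb Q}$ by rigidity of subgroups.

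By Lemma 3(a), the image of $y_j$ in $G_{j-1}$ is an $F_0$-point. So $B_j\subset\ker(G_j\to G_{j-1})$. Put $B=\prod B_j$ and $E=\Omega(\tilde G/B)$. The image of $y_j$ in $G_j/B_j$ is also an $F_0$-point, so $E$ annihilates $\mathcal D$.

Let $\mathcal R$ be the kernel of $(U(v)+E)\otimes F\to\Omega_{F/\mathbf C}$. The forms in $U(v)+E$ are closed and annihilate $\mathcal D$, so their Lie derivatives along $\mathcal D$ vanish. Hence $\mathcal R$ is stable under $\mathcal D$ acting on coefficients, and its reduced echelon basis has coefficients in $F_0$.

Let $\xi=(\xi_j)_j$ belong to this basis. Since $\mathbf Z$ is a product, each $\xi_j$ maps to zero in $\Omega_{F/\mathbf C}$. So $\xi_j$ is an invariant form over $F_0$ that vanishes on $Y_j$, and therefore on $B_j$. This shows that $\mathcal R\subset E\otimes F$. Consequently
$$\operatorname{rank}U(v)=\operatorname{rank}(U(v)+E)=e-f+\dim U(v)|_B,$$
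where $f$ is the generic fibre dimension of $\mathbf Z\to\tilde G/B$.

The generic fibre dimension of $\mathbf Z_j\to G_j/B_j$ is at most the dimension of the fibre of $V_j$ through $\mathbf x_j$. That dimension is $f_j$, because $\mathbf x_j$ is generic over $\overline{\mathbb Q}$. So $f\le\sum f_j$. If $f>0$, Lemma 3(b) gives $\dim U|_B\ge f+1$. In all cases, then, $\dim U(v)|_B\ge f$. ∎

### 5.3. Line bundles

On $\bar G_j$ fix a nef bundle $\bar L_j=\bar M_j+\bar N_j+c$ with $c\ge1$ and $L_j$ very ample. Here $N_j$ is ample and symmetric on $A_j$, and $\bar M_j$ is a multiple of the sum of the $\bar M(\chi)$ over a basis of characters. Put
$$\bar M'=\sum\lambda_j\bar M_j,\qquad\bar N'=\sum\lambda_j\bar N_j,\qquad\bar L=\sum\lambda_j\bar L_j,\qquad\mathfrak h=h_{\bar L}(x)\ge1.$$

Intersection numbers and sections "on $Z$" are taken on a smooth projective model over $K$ on which all the divisors involved are defined. The Chow form bound gives $\bar L_j^{e_j+1}\cdot Z_j\ll1/\lambda_j$. Expanding on the product yields
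$$L^e\ll\Lambda,\qquad\bar L^{e+1}\ll\Lambda.\tag{3}$$

Let $N$ be the pullback to $\tilde A$ of the quotient polarization that $N'$ induces on the abelian part of $\tilde G/\Delta H_k^0$. Thus $\hat h_N(y)$ is the minimum of $\hat h_{N'}$ on the coset $y+\pi\Delta H_k^0$. Both $\bar N$ and $\bar N'-\bar N$ are nef. We have
$$\theta:=c_1(\bar N)=\sum_ai\,\alpha_a\wedge\bar\alpha_a,\qquad\alpha_a=S\beta_{a,k},$$
where $(\beta_{a,k})_a$ is any orthonormal basis of the abelian part of $U_k$, for the fixed Hermitian product given by $\sum N_j$. The limits $\beta_a$ form a basis of $U_A$.

For $\chi=(\chi^{(j)})_j\in X(\tilde G)$, the Cauchy–Schwarz inequality gives
$$|\hat h_{S\chi}|\ll\sum_j\lambda_j|\chi^{(j)}|\,\hat h_{N_j}^{1/2}\le\Big(\sum_j\lambda_j^{1/2}|\chi^{(j)}|\Big)\hat h_{N'}^{1/2}.\tag{4}$$

Suppose that $\chi$ is a bounded rational character in $U_k$. Then $S\chi$ comes from $\tilde G/\Delta H_k$, so we may minimize (4) over cosets. Also, $x$ agrees with $\Delta z_k$ modulo $\Delta H_k$. We obtain
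$$|\hat h_{S\chi}|\ll\hat h_N^{1/2},\qquad h_{\bar M(S\chi)}(x)\to0,\qquad h_{\bar N}(x)\to0.\tag{5}$$

### 5.4. A lower bound for degrees

Put $\psi(t)=\log(e^t+e^{-t})$. For any real $c$, replacing $|\ell_\chi|$ by $\psi(\ell_\chi-c)$ gives another continuous semipositive metric on $M(\chi)$ at the complex place.

**Lemma 5.** *Let $\chi_{i,k}\to\chi_i$ $(1\le i\le p)$ be rational characters of $\tilde G$, and let $\beta'_{a,k}\to\beta'_a$ $(1\le a\le e-p)$ in $\Omega(\tilde A)$. Suppose that*
$$\omega=\chi_1\wedge\dots\wedge\chi_p\wedge\beta'_1\wedge\dots\wedge\beta'_{e-p}$$
*is non-zero on $Z$. Let $\vartheta\ge\sum_ai\,S\beta'_{a,k}\wedge\overline{S\beta'_{a,k}}$ be an invariant $(1,1)$-form on $\tilde A$. Then*
$$M(S\chi_{1,k})\cdots M(S\chi_{p,k})\cdot\vartheta^{e-p}\gg\Lambda.$$

*Proof.* Work on the product of the resolutions from §5.1. There $\omega$ is a logarithmic form with at most $p$ polar factors.

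We first show that $\omega$ has a non-zero $p$-fold residue, using the mixed Hodge structure of the complement of the boundary [De]. Since $\chi_i+\bar\chi_i=2\,d\ell_{\chi_i}$, the class of $\chi_i$ lies in $F^1\cap\bar F^1$. So $[\omega]\in F^e\cap\bar F^p$. If all $p$-fold residues vanished, $[\omega]$ would lie in $F^e\cap\bar F^p\cap W_{e+p-1}=0$. This is impossible, because logarithmic forms inject into cohomology.

So there is a closed stratum $Y=\prod Y_j$ of codimension $p$ with two properties. The matrix of residues of the $\chi_i$ along the $p$ boundary components through $Y$ is invertible, and $\bigwedge_a\beta'_a$ is non-zero on $Y$. (For $p=0$, $Y$ is the whole variety.) We may take the same stratum of the family for almost all $k$.

Let $\nu=(\nu_{il})$ be the residue matrix of the $S\chi_{i,k}$. The scaling $S$ acts factor by factor, and residues and homology classes do not depend on $k$. Hence
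$$|\det\nu|\gg\prod_j\lambda_j^{e_j-\dim Y_j},\qquad\int_Y\vartheta^{e-p}\gg\prod_j\lambda_j^{\dim Y_j}.\tag{6}$$

Now fix $k$, and put $\ell_i=\ell_{S\chi_{i,k}}$. For all real $c_i$, the intersection number equals
$$\int_Z\bigwedge_i dd^c\psi(\ell_i-c_i)\wedge\vartheta^{e-p},$$
and the integrand is non-negative. Near a general point of $Y=\{t_1=\dots=t_p=0\}$, the function $\ell_i-\sum_l\nu_{il}\log|t_l|$ is pluriharmonic.

Take $c_i=-R\sum_l\nu_{il}$, substitute $t=e^{-R}t'$, and let $R\to\infty$. The form $\vartheta$ tends to its restriction to $Y$. The limit of the other factor has integral $2^p|\det\nu|$ over $t'\in(\mathbb C^\times)^p$, since $\int\psi''=2$. By a partition of unity and Fatou's lemma, the intersection number is at least $2^p|\det\nu|\int_Y\vartheta^{e-p}$. Now apply (6). ∎

## 6. A small section

**Proposition 6.** *There are a fixed rational $\epsilon>0$ and divisors $\bar M_*$ such that:*

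- *$\bar M_*$ is a sum of boundedly many divisors $\bar M(S\chi_1,\dots,S\chi_m)$, with $m$ and the rational characters $\chi_i$ bounded;*
- *$h_{\bar M_*+\bar N}(x)=o(\mathfrak h)$;*
- *some positive multiple of $\bar M_*+\bar N-\epsilon\bar L$ has a small section on $Z$, defined over $K$.*

We distinguish two cases, according to whether $U_T$ has non-zero projection to the first summand $\Omega(G_1)$.

### 6.1. The projection of $U_T$ is non-zero

Choose a cocharacter $v$ of the torus of $G_1$, viewed as a tangent vector, and a real $\chi_0\in U_T$ with $\chi_0(v)=1$. Let $e-p$ be the rank of $U_A$ on $Z$. We have $U_A\subset U(v)$. By Lemma 4 there are real $\chi_1,\dots,\chi_p\in U_T\cap U(v)$ that, together with $U_A$, have rank $e$.

Choose rational characters $\chi_{i,k}\in U_k$ tending to $\chi_i$, with
$$\chi_{0,k}(v)=1,\qquad\chi_{i,k}(v)=0\quad(i\ge1).\tag{7}$$
Put $\omega_i=S\chi_{i,k}$, $\ell_i=\ell_{\omega_i}$, $\ell=(\ell_0,\dots,\ell_p)$ and $\bar M=\bar M(\omega_0,\dots,\omega_p)$.

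Apply Lemma 1 on $\tilde G/\Delta H_k^0$, using (5). For a large constant $C_0$ and every rational $0<\tau\le1$, the bundle
$$\bar P=\tau\bar M+\bar N+C_0\tau^2$$
is nef. Moreover $\bar P\preceq C\bar L$ for a constant $C$. We will prove, with constants independent of $\tau$, that
$$P^e\ll(\tau^p+o(1))\Lambda,\qquad\bar P^{e+1}\gg\tau^{p+1}\Lambda.\tag{8}$$

These estimates suffice. Together with (3), they give constants $c_1,C_1>0$ such that
$$\bar P^{e+1}-(e+1)\bar P^e\cdot(C_0\tau^2+\epsilon\bar L)\ge\big(c_1\tau^{p+1}-C_1\tau^{p+2}-C_1\epsilon-o(1)\big)\Lambda.$$
This is positive if we fix first $\tau$ and then $\epsilon$ small enough. By (I3) and (5), the proposition holds with $\bar M_*=\tau\bar M$.

**Step 1: the upper bound in (8).** We have $M^iN^{e-i}\ll L^iN^{e-i}\ll\Lambda$. Since $Z$ is a product,
$$L^iN^{e-i}=\Lambda\cdot\Big(\sum_jL_j\Big)^i\cdot\Big(\sum_a\sqrt{-1}\,\beta_{a,k}\wedge\bar\beta_{a,k}\Big)^{e-i}.$$
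The homology class of the closure of $Z$ is constant, so the last intersection number converges to the one formed with the $\beta_a$. For $i<p$ this limit is zero, because $U_A$ has rank $e-p$. Expanding $P^e$ gives the upper bound.

**Step 2: reduction to a local integral.** Let $\Psi(u)=\max_a|a\cdot u|$, where $a$ runs over a finite set of rational points of the unit ball of $\mathbb R^{p+1}$. Let $\bar M_\Psi$ be the divisor attached to the characters $\sum_ia_i\omega_i$. Its Green function is $\Psi(\ell)$.

Taking $C_0$ large, independently of $\Psi$, the bundle $\bar P_\Psi=\tau\bar M_\Psi+\bar N+C_0\tau^2$ is nef. Also $\bar P_\Psi\preceq(p+1)\bar P$. By (I1), and since $[K:\mathbb Q]\ll1$,
$$\bar P^{e+1}\gg\tau\bar M_\Psi\cdot\bar P_\Psi^e\gg\tau^{p+1}\int_Z\Psi(\ell)\,(dd^c\Psi(\ell))^p\wedge\theta^{e-p}.$$
Let $\Psi$ tend to the Euclidean norm. By Bedford–Taylor continuity,
$$\bar P^{e+1}\gg\tau^{p+1}\mathcal E,\qquad\mathcal E=\int_{Z\setminus\{\ell=0\}}|\ell|\,(dd^c|\ell|)^p\wedge\theta^{e-p}.$$
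It remains to prove $\mathcal E\gg\Lambda$.

For a set $J$ of $e-p$ indices, put
$$\eta_{i,J}=(-1)^i\,\omega_0\wedge\dots\wedge\widehat{\omega_i}\wedge\dots\wedge\omega_p\wedge\bigwedge_{a\in J}\alpha_a.$$
Write $|\eta|^2$ for the positive measure attached to a form $\eta$ of top holomorphic degree. The Hessian of $|u|$ is $|u|^{-1}$ times the orthogonal projection onto $u^\perp$. Since $\ell$ is pluriharmonic, there is a constant $c>0$ such that
$$|\ell|\,(dd^c|\ell|)^p\wedge\theta^{e-p}=c\,|\ell|^{-p-1}\sum_J\Big|\sum_i\ell_i\,\eta_{i,J}\Big|^2.\tag{9}$$

**Step 3: mass in a bounded region.** By Lemma 5, the measure
$$m=\bigwedge_{i=1}^pdd^c\psi(\ell_i)\wedge\theta^{e-p}$$
on $Z$ has mass $\gg\Lambda$. Pointwise, $m\ll\sum_J|\eta_{0,J}|^2$.

Let $\bar P_i$ be $\bar M(\omega_i)+\bar N+C_0$, with $|\ell_i|$ replaced by the larger function $\psi(\ell_i)$ at the complex place. It is nef and $\preceq C\bar L$. Let $g=g_1+g'$ be the Green function of $\bar M'$, split according to $Z=V_1\times Z'$. By (I1) and (3),
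$$\int g\,dm\ll\bar M'\cdot\bar P_1\cdots\bar P_p\cdot\bar N^{e-p}\ll\Lambda.$$

So for a large fixed $R$, at least half of the mass of $m$ lies in $\mathcal B_1\times\mathcal B'$, where
$$\mathcal B_1=\{g_1\le R\}\subset V_1(\mathbb C),\qquad\mathcal B'=\{g'\le R\}\subset Z'(\mathbb C).$$
The set $\mathcal B_1$ is compact, independent of $k$, and has non-empty interior. On $\mathcal B_1\times\mathcal B'$ we have $|\ell|\ll1$, and
$$\sum_J\int_{\mathcal B_1\times\mathcal B'}|\eta_{0,J}|^2\gg\Lambda.\tag{10}$$

**Step 4: an inequality on the fixed factor.** Let $\mathcal H$ be the finite-dimensional space of restrictions to $V_1$ of invariant $e_1$-forms on $G_1$. We claim that the linear map
$$(X(G_1)\oplus\mathbb R)\otimes_{\mathbb R}\mathcal H\longrightarrow L^2(\mathcal B_1),\qquad(\chi,c)\otimes\xi\longmapsto(\ell_\chi+c)\,\xi,\tag{11}$$
is injective.

Let $\chi'_1,\dots,\chi'_t$ be a basis of $X(G_1)$, and suppose that $\xi_0+\sum_l\ell_{\chi'_l}\xi_l=0$ on an open set. Applying $\bar\partial$ gives $\sum_l\overline{\chi'_l}\wedge\xi_l=0$. Separating holomorphic and antiholomorphic variables, we get $\sum_l\overline{\chi'_l(y')}\otimes\xi_l(y)=0$ for independent points $y,y'$. The forms $\chi'_l$ are linearly independent on $V_1$, because $V_1$ is transverse. So $\xi_l=0$ for all $l\ge1$, and then $\xi_0=0$. This proves the claim.

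Thus the $L^2$-norm is a norm on the source of (11), which is a fixed finite-dimensional space. Fix $J$ and a smooth point $z\in Z'(\mathbb C)$. Contracting $\eta_{i,J}$ with a generator of $\det T_zZ'$ gives an element $\xi_i\in\mathcal H$. On $V_1\times\{z\}$ we have $\ell_i=\ell_{\chi_{i,k}^{(1)}}+c_i$ for real constants $c_i$. So $\sum_i\ell_i\xi_i$ is the image under (11) of
$$\sum_i(\chi_{i,k}^{(1)},c_i)\otimes\xi_i.$$
By (7), contracting this tensor with $v$ gives $\xi_0$. This contraction is a fixed linear map. Hence, with a constant independent of $k$ and $z$,
$$\int_{\mathcal B_1}\Big|\sum_i\ell_i\xi_i\Big|^2\gg\int_{\mathcal B_1}|\xi_0|^2.$$

Integrate over $z\in\mathcal B'$ and sum over $J$. By (9) and (10), we get $\mathcal E\gg\Lambda$. This proves (8).

### 6.2. The projection of $U_T$ is zero

Approximate a real basis of $U_T$ by rational characters in $U_k$. Their first components tend to zero. Delete these components, and call the resulting characters $\chi_{i,k}$. Put $\bar M_*=\sum_i\bar M(S\chi_{i,k})$. By (5), $h_{\bar M_*}(x)=o(\mathfrak h)$.

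By (4) and Lemma 1, the bundle $\bar M_*+\delta(\bar N'+1)$ is nef for suitable positive rationals $\delta\to0$. Put
$$\bar P=\bar M_*+\delta(\bar N'+1)+\bar N.$$
Then $\bar P\preceq C\bar L$, and $P^e\gg\Lambda$ by Lemmas 4 and 5. If $\bar P^{e+1}\gg\Lambda$, the proposition follows from (I3), applied to $\bar P$ and $\delta(\bar N'+1)+\epsilon\bar L$. So we assume
$$\bar P^{e+1}=o(\Lambda)$$
and derive a contradiction.

**Step 1: limit measures.** The current $\gamma=c_1(\bar M_*)$ is pulled back from $Z'$. Let $\mathrm{pr}:Z\to V_1$ be the projection, and put
$$\mu=\lim\Lambda^{-1}\mathrm{pr}_*(\gamma+\theta)^e,\qquad\mu_{ab}=\lim\Lambda^{-1}\mathrm{pr}_*\big(e\cdot i\alpha_a\wedge\bar\alpha_b\wedge(\gamma+\theta)^{e-1}\big).$$
Each of these push-forwards is the pullback to $V_1$ of an invariant $(e_1,e_1)$-form on $A_1$. Their total variations are $\ll\Lambda$. So the limits exist in a fixed finite-dimensional space of real-analytic densities. Such a density is determined by its integrals against smooth functions on $A_1(\mathbb C)$. Since $\delta\to0$, replacing $\gamma+\theta$ by $c_1(\bar P)$ does not change the limits. In particular $\mu\ne0$.

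The space $U$ has rank $e$ on $Z$, and $U_T$ vanishes on $\operatorname{Lie}G_1$. So we can choose a smooth point $y\in V_1$ at which the density $\mu$ is non-zero, and a vector $v\in T_yV_1$ not annihilated by $U_A$. The measure $\mu$ does not depend on the orthonormal bases. Choose them so that $\beta_{a,k}(v)=0$ for $a\ge2$. Then $U(v)=U_T\oplus\langle\beta_a:a\ge2\rangle$.

Put $\vartheta=\theta-i\alpha_1\wedge\bar\alpha_1$. Since $(\alpha_1\wedge\bar\alpha_1)^2=0$,
$$\mu-\mu_{11}=\lim\Lambda^{-1}\mathrm{pr}_*(\gamma+\vartheta)^e.$$
This density vanishes at $y$, because $\vartheta$ annihilates $v$. It has positive mass, by Lemmas 4 and 5. Hence $\mu_{11}$ is not a constant multiple of $\mu$. We can therefore choose a smooth real function $f$ on $A_1(\mathbb C)$ with
$$\int f\,d\mu=0,\qquad\int f\,d\mu_{11}\ne0.\tag{12}$$

**Step 2: equidistribution on $Z\times Z$.** We use the variational principle of [SUZ] and [Yu]. Let $\sigma:\tilde A^2\to\tilde A$ be the addition map. For fixed rational $t\in[0,\frac12]$, put
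$$\bar P_t=\bar P\boxplus\bar P+t\,(\sigma^*\bar N-\bar N\boxplus\bar N).$$
The bundles $\bar P_t$, $\bar P_t-\frac12\bar P_0$ and $2\bar P_0-\bar P_t$ are nef. In particular $P_t^{2e}\asymp\Lambda^2$.

Put $F=f\otimes f$. By (I2), for each $k$ there is a generic sequence in $Z\times Z$ whose $\bar P_0$-heights have upper limit at most $2\bar P^{e+1}/P^e=o(1)$. Its $\bar P_t$-heights are at most twice as large. Passing to a subsequence, the averages of $F$ over its Galois orbits over $K$ converge to a number $a_k$.

Let $\bar O(F)$ be the trivial bundle with Green function $F$ at the complex place, whose weight is $w=2/[K:\mathbb Q]\gg1$. For a large fixed $C$, put $\bar Q=C(\bar N_1\boxplus\bar N_1+1)$. Then $\bar Q\pm\bar O(F)$ is nef.

For small rational $u>0$, apply the second part of (I3) to $\bar P_t+u(\bar Q\pm\bar O(F))$ and $u\bar Q$. All the intersection numbers involved are $\ll\Lambda^2$, by (3). We get
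$$o(1)\pm uw\,a_k\ \ge\ \pm uw\,\frac{\int F\,c_1(\bar P_t)^{2e}}{P_t^{2e}}-O(u^2).$$
Take the limit in $k$, and then let $u\to0$. This shows that the limit of the normalized integral is $\lim a_k$, which does not depend on $t$. For $t=0$ it is zero, by (12). So the polynomial
$$t\longmapsto\Lambda^{-2}\int F\,c_1(\bar P_t)^{2e}$$
tends to zero coefficient by coefficient.

**Step 3: the quadratic coefficient.** With primes denoting forms on the second factor,
$$c_1(\bar P_t)=c_1(\bar P_0)+t\varpi,\qquad\varpi=\sum_ai(\alpha_a\wedge\bar\alpha'_a+\alpha'_a\wedge\bar\alpha_a).$$
Only the part of $\varpi^2$ of type $(1,1)$ on each factor contributes to the coefficient of $t^2$. That part is
$$-2\sum_{a,b}(i\alpha_a\wedge\bar\alpha_b)\wedge(i\alpha'_b\wedge\bar\alpha'_a).$$
So the coefficient of $t^2$ tends to a negative constant times $\sum_{a,b}|\int f\,d\mu_{ab}|^2$. This is non-zero by (12), which contradicts Step 2. Proposition 6 is proved. ∎

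## 7. Proof of Theorem 2

Let $\mathbf s$ be a small section of $D(\bar M_*+\bar N-\epsilon\bar L)$. The integer $D$ depends on $k$, and by taking powers we may make it as large and divisible as we need. Put $\mathcal N=N-\epsilon N'$. On the smooth locus of $Z$, we view $\mathbf s$ as a regular section of $D\mathcal N$ with
$$\log\|\mathbf s\|_v\le Dg_v,\tag{13}$$
where $g_v$ is the Green function of the boundary divisor $\bar M_*-\epsilon(\bar L-\bar N')$.

### 7.1. Local coordinates

Embed $\bar G_j$ by $L_j$, and choose a homogeneous coordinate $X_{j0}$ that does not vanish identically on $V_j$. Among the resulting affine coordinates $z_{jl}$, choose a tuple $u_j$ whose value at $\mathbf x_j$ is a transcendence basis of $\mathcal K_j(\mathbf x_j)$ over $\mathcal K_j$.

Each coordinate $z=z_{jl}$ satisfies on $\mathbf Z_j$ an equation $F_{jl}(u_j,z)=0$ over $\mathcal K_j$, with $\partial_zF_{jl}\ne0$ at $\mathbf x_j$. We specialize these equations at $k$, enlarging $K$ by a bounded degree. They have bounded degree and height $\ll1/\lambda_j$. So $Z_j$ is smooth at $x_j$, with local parameters $t_j=u_j-u_j(x_j)$. Let $\phi(t)=(\phi_j(t_j))_j$ be the resulting parametrization of $Z$ near $x$.

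**Lemma 7.** *Fix $\eta>0$. For the places $v$ of $K(x)$ there are radii $0<\rho_{j,v}\le1$ and numbers $\eta_v\ge0$ with*
$$\sum_v\log(1/\rho_{j,v})\ll_\eta\mathfrak h/\lambda_j,\qquad\sum_v\eta_v\le\eta,$$
*such that the following hold on the polydisc $|t_j|_v<\rho_{j,v}$. The map $\phi$ converges, with values in the smooth locus of $Z$. The function $g_v\circ\phi$ varies by at most $\eta_v$. The bundle $\phi^*(D\mathcal N)$ has a generator whose log-norm varies by at most $D\eta_v$.*

*Proof.* Put $y=z-z(x_j)$. After division by $\partial_zF_{jl}(x_j)$, the equation for $z$ reads $y=E(t_j,y)$, where $E$ has no constant term and no term linear in $y$ alone. The polynomial $E$ has bounded degree. Its coefficients have height $\ll\mathfrak h/\lambda_j$, since $h_{\bar L_j}(x_j)\le\mathfrak h/\lambda_j$.

Let $b_v$ be the maximum of $1$ and the absolute values of these coefficients, multiplied by a large constant if $v$ is archimedean. For $|t_j|_v<b_v^{-2}$, iteration of $y\mapsto E(t_j,y)$ converges to an analytic solution with $|y|_v<b_v^{-1}$ and $|\partial_yE|_v<1$. This gives convergence and smoothness, with radii of the required size.

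Fix affine coordinates on $G_j$ centred at the identity. The subtraction map is given near the diagonal by finitely many fixed rational formulas. So each coordinate of $\phi_j(t_j)-x_j$ has the form $a/(1+b)$. Here $a$ and $b$ are polynomials in the variables $y$, without constant term, of bounded degree, and with coefficients of height $\ll\mathfrak h/\lambda_j$. By Schwarz's lemma, we can shrink the radii, keeping the stated bound, so that these coordinates have absolute value less than $1$.

Outside the places above a fixed finite set of places of $\mathbb Q$, the point $\phi(t)-x$ then reduces to the identity of a model of $\tilde G$ with good reduction. Hence all the $\ell_{\chi,v}\circ\phi$ are constant. Also $\pi\phi(t)$ stays in one residue class, on which $D\mathcal N$ has a generator of constant norm. At these places we take $\eta_v=0$.

At the remaining places, shrinking the radii by a fixed factor makes $\phi(t)-x$ as close to the identity as we wish. This controls $g_v$, because the $\ell_{\chi,v}$ are continuous homomorphisms and the characters involved are bounded.

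Finally, $\mathcal N$ is a linear combination, with bounded rational coefficients, of finitely many fixed very ample symmetric bundles. For each of them, the log-ratio of the canonical metric to the standard projective metric is uniformly continuous for the projective distance, by Tate's series. Addition on $\tilde A$ is also uniformly continuous. So the homogeneous coordinate that is largest at $\pi(x)$ is a generator of nearly constant norm. Taking the corresponding tensor product proves the lemma. ∎

### 7.2. The section vanishes to high order

Among the multi-indices of the non-zero Taylor coefficients of $\mathbf s$ at $x$, choose $\mathbf i$ minimizing $\iota=\sum_j|\mathbf i_j|/\lambda_j$. The corresponding coefficient is a non-zero vector $a$ in the fibre of $D\mathcal N$ at $x$. By minimality, it does not depend on the local generator used.

By (13), Lemma 7 and Cauchy's inequality,
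$$\log\|a\|_v\le Dg_v(x)+2D\eta_v+\sum_j|\mathbf i_j|\log(1/\rho_{j,v}).$$
Since $\sum_v\log\|a\|_v=-D\hat h_{\mathcal N}(\pi x)$, summing over $v$ gives
$$0\le D\big(h_{\bar M_*+\bar N}(x)-\epsilon\mathfrak h+2\eta\big)+O_\eta(\mathfrak h\,\iota).$$
Take $\eta=\epsilon/4$. As $\mathfrak h\ge1$ and $h_{\bar M_*+\bar N}(x)=o(\mathfrak h)$, we conclude that
$$\iota\gg D.\tag{14}$$

### 7.3. From the section to a polynomial

Fix an integer $C\ge2$ such that the Green functions of $\bar M_*$ are at most those of $C\bar M'$. Put $D_j=C\lambda_jD$.

The symmetric bundle $CN'-\mathcal N$ is ample. For $D$ sufficiently divisible, its $D$-th multiple has a section $\mathbf s'$ over $K$ with
$$\mathbf s'(\pi x)\ne0,\qquad\sum_v\log^+\|\mathbf s'\|_{v,\sup}\le D.$$
To find one, pull back a generating system of sections of some multiple by $[n]$, for large $n$. This multiplies the bundle by $n^2$ and leaves the supremum norms unchanged.

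By (13), $\mathbf s\mathbf s'$ has norm at most $\|\mathbf s'\|_{v,\sup}$ as a section of $CD(\bar M'+\bar N')$. Dividing by $\prod_jX_{j0}^{D_j}$ gives a non-zero function $\varphi\in K(Z)$, regular at $x$. On the smooth affine part of $Z$ it satisfies
$$|\varphi|_v\le c_v\prod_j\max_l(1,|z_{jl}|_v)^{D_j},\qquad\sum_v\log^+c_v\ll D.$$

Let $q_j(u_j)$ be the product of the leading coefficients in $z$ of the $F_{jl}$. The usual bound for the roots of a polynomial gives
$$|q_j|_v\max_l(1,|z_{jl}|_v)\le c_{j,v}\max(1,|u_j|_v)^{O(1)},\qquad\sum_v\log^+c_{j,v}\ll1/\lambda_j.$$
So the function $\varphi'=\varphi\prod_jq_j^{D_j}$ satisfies
$$|\varphi'|_v\le c'_v\prod_j\max(1,|u_j|_v)^{O(D_j)},\qquad\sum_v\log^+c'_v\ll D.\tag{15}$$

The extension $K(Z)/K(u_1,\dots,u_s)$ has bounded degree. By (15), the coefficients of the characteristic polynomial of $\varphi'$ are rational functions of polynomial growth, so they are polynomials. Let $\Pi\ne0$ be the norm of $\varphi'$. By (15), it has degree $O(D_j)$ in $u_j$. Bounding its coefficients by its values on the unit torus at each place gives $h(\Pi)\ll D$.

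The characteristic equation shows that $\varphi'$ divides $\Pi$ in the local ring of $Z$ at $x$. So by (14), $\Pi$ has index $\gg1$ at $(u_j(x_j))_j$ with respect to a fixed multiple of $(D_j)_j$.

### 7.4. The contradiction

Discard the blocks with $e_j=0$; the first block remains. The ratios of consecutive $D_j$ tend to infinity, so (PT) applies to $\Pi$.

Hence there is an index $j$, the same for almost all $k$, such that $u_j(x_j)$ is a zero of a non-zero polynomial of bounded degree. This polynomial is defined over a number field of bounded degree, and has height $\ll D/D_j\ll1/\lambda_j$.

Normalize one coefficient to be $1$. As $k$ varies, these polynomials define a non-zero polynomial over $\mathcal K_j$ that vanishes at $u_j(\mathbf x_j)$. But $u_j(\mathbf x_j)$ is algebraically independent over $\mathcal K_j$. This contradiction proves Theorem 2, and with it Theorems A and B and Corollary C. ∎

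## References

- [Ax] J. Ax, *On Schanuel's conjectures*, Ann. of Math. 93 (1971).
- [BD] F. Barroero, G. A. Dill, *Distinguished categories and the Zilber–Pink conjecture*, Amer. J. Math. 147 (2025).
- [BDK] F. Barroero, G. A. Dill, L. Kühne, *Intersecting a curve in an abelian variety with multiples of another curve*, arXiv:2610.10212.
- [BKS] F. Barroero, L. Kühne, H. Schmidt, *Unlikely intersections of curves with algebraic subgroups in semiabelian varieties*, Selecta Math. 29 (2023).
- [BMZ1] E. Bombieri, D. Masser, U. Zannier, *Intersecting a curve with algebraic subgroups of multiplicative groups*, IMRN (1999).
- [BMZ2] E. Bombieri, D. Masser, U. Zannier, *Anomalous subvarieties: structure theorems and applications*, IMRN (2007).
- [BMZ3] E. Bombieri, D. Masser, U. Zannier, *Intersecting a plane with algebraic subgroups of multiplicative groups*, Ann. Sc. Norm. Super. Pisa 7 (2008).
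- [CL] A. Chambert-Loir, *Points de petite hauteur sur les variétés semi-abéliennes*, Ann. Sci. ENS 33 (2000).
- [De] P. Deligne, *Théorie de Hodge II*, Publ. Math. IHÉS 40 (1971).
- [Ev] J.-H. Evertse, *An explicit version of Faltings' Product Theorem and an improvement of Roth's lemma*, Acta Arith. 73 (1995).
- [Fa] G. Faltings, *Diophantine approximation on abelian varieties*, Ann. of Math. 133 (1991).
- [Ha] P. Habegger, *On the bounded height conjecture*, IMRN (2009).
- [HP] P. Habegger, J. Pila, *O-minimality and certain atypical intersections*, Ann. Sci. ENS 49 (2016).
- [Kü] L. Kühne, *Points of small height on semiabelian varieties*, J. Eur. Math. Soc. 24 (2022).
- [Ma] G. Maurin, *Courbes algébriques et équations multiplicatives*, Math. Ann. 341 (2008).
- [OAI] OpenAI, *The abelian Zilber–Pink conjecture*, preprint, 24 September 2026, github.com/openai/math.
- [Pi] R. Pink, *A common generalization of the conjectures of André–Oort, Manin–Mumford, and Mordell–Lang*, preprint, 2005.
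- [Ré] G. Rémond, *Approximation diophantienne sur les variétés semi-abéliennes*, Ann. Sci. ENS 36 (2003).
- [SUZ] L. Szpiro, E. Ullmo, S. Zhang, *Équirépartition des petits points*, Invent. Math. 127 (1997).
- [Yu] X. Yuan, *Big line bundles over arithmetic varieties*, Invent. Math. 173 (2008).
- [YZ] X. Yuan, S. Zhang, *Adelic line bundles on quasi-projective varieties*, arXiv:2105.13587.
- [Zh] S. Zhang, *Small points and adelic metrics*, J. Algebraic Geom. 4 (1995).
- [Zi] B. Zilber, *Exponential sums equations and the Schanuel conjecture*, J. London Math. Soc. 65 (2002).
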